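\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Theorem}[definition]{Theorem}
\newtheorem{Proposition}[definition]{Proposition}
\newtheorem{Lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\hRic}{\widehat{\mathrm{Ric}}}
\newcommand{\hs}{\hat\sigma}
\newcommand{\dhs}{\dot{\hat\sigma}}
\newcommand{\kk}{\mathbf k}
\setlist[enumerate]{label=(\roman*),leftmargin=2.8em}

\title{The Hawking--Penrose singularity theorem for\\ Lipschitz Lorentzian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

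\begin{document}
\maketitle

\begin{abstract}
We prove the Hawking--Penrose singularity theorem, including its extension by Galloway and Senovilla to trapped submanifolds of higher codimension, for locally Lipschitz Lorentzian metrics. The spacetime need only be chronological, and geodesics may branch. The strongest previous version required a $C^1$-metric, causality and a non-branching assumption. We approximate a given maximising curve by null geodesics of smooth Kaluza--Klein metrics, whose potential confines them to that curve, and we control the curvature errors by averaging. The method also yields Penrose's theorem for Lipschitz metrics.
\end{abstract}

\section{Introduction}\label{sec:intro}

A singularity theorem for $C^2$-metrics leaves open the possibility that incompleteness is avoided by a mild loss of differentiability. Hawking and Ellis raised this issue in \cite[Sec.~8.4]{HE}, and locally Lipschitz metrics are the natural class in which to settle it. This class contains thin shells and impulsive gravitational waves, whose curvature has $\delta$-singularities. It is also the threshold below which basic facts of causality theory, such as the push-up principle, can fail \cite{CG,GKSS}.

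This paper concerns the following classical result.

\begin{Theorem}[\cite{HP,GS}]\label{classical}
Let $(M,g)$ be a chronological spacetime with a $C^2$-metric satisfying the strong energy condition and the genericity condition. Suppose that $M$ contains a compact achronal set without edge, a closed trapped surface, a trapped point, or a closed trapped submanifold of higher codimension along whose normal null geodesics the curvature condition of \cite{GS} holds. Then $(M,g)$ is causally geodesically incomplete.
\end{Theorem}

Graf, Grant, Kunzinger and Steinbauer \cite{GGKS} extended this to $C^{1,1}$-metrics. They had to assume that $M$ is causal, and they expected that chronology should suffice. After Graf \cite{Graf} had proved the theorems of Hawking and of Penrose for $C^1$-metrics, Kunzinger, Ohanyan, Schinnerl and Steinbauer \cite[Thm.~6.3]{KOSS} obtained Theorem~\ref{classical} for causal $C^1$-spacetimes, under the additional hypothesis that maximising causal geodesics do not branch. To our knowledge this is the strongest version so far.

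For Lipschitz metrics, Hawking's theorem was proved by Calisti, Graf, Hafemann, Kunzinger and Steinbauer \cite{CGHKS}. They left Penrose's theorem open and singled out the Hawking--Penrose theorem as particularly difficult. Related recent results are Hawking's theorem for $W^{1,p}$-metrics with $L^p$-curvature \cite{KRSV}, comparison theory for Lipschitz spacetimes \cite{BS}, a timelike splitting theorem for globally hyperbolic $C^1$-spacetimes that does not assume non-branching \cite{BGMOS}, and a Penrose theorem for continuous metrics under a synthetic null energy condition, in which the parametrisation of the null generators is part of the data \cite{CMM}.

We prove Theorem~\ref{classical} for \emph{locally Lipschitz} metrics on \emph{chronological} spacetimes, with \emph{no assumption on branching} (Theorem~\ref{main}). The removal of the non-branching hypothesis is new already for $C^1$-metrics, and the weakening of causality to chronology is new already for $C^{1,1}$-metrics. We also obtain Penrose's theorem for Lipschitz metrics (Theorem~\ref{penrose}).

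\smallskip
There are two obstacles. First, the maximisers of smooth approximations $g_\eps$ need not converge to a prescribed maximiser $\gamma$ of $g$. This is the source of the extra hypotheses in \cite{GGKS,KOSS}. We work in an immersed tube around $\gamma$ and maximise the penalised functional
\[
 L_{g_\eps}(\sigma)-\int_\sigma\phi\,dt ,
\]
where $t$ is a time coordinate and $\phi\ge0$ vanishes exactly on $\gamma$. The penalty selects $\gamma$ even when $\gamma$ is null. The functional is the action of a charged particle, so its maximisers lift to null geodesics of the Kaluza--Klein metric $g_\eps+(dy+\phi\,dt)^2$. This correspondence was used by Caponio and Minguzzi \cite{CaMi,Min03} to solve the Lorentz force equation. What makes it useful here is gauge invariance: the penalty changes the curvature by an amount that is small near $\gamma$ uniformly in $\eps$, although the curvature of $g_\eps$ is unbounded.

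Second, for Lipschitz $g$ the curvature of $g_\eps$ differs from the mollified curvature of $g$ by an error that is bounded, but small only in $L^p$ for $p<\infty$. This says nothing along any one geodesic. We therefore let the endpoint of the maximiser range over a small ball in the future of $\gamma$, and average. This step follows the segment inequality of Cheeger and Colding \cite{CC} and its timelike use in \cite{GKOS,CGHKS}. The idea of treating null geodesics through nearby timelike ones appears in \cite{BGG}, where Penrose's theorem for smooth metrics is reproved in this way. Once the approximating geodesics are available, the Cauchy--Schwarz inequality for the index form replaces the matrix Riccati analysis of \cite{GGKS,KOSS}.

\bigskip
We now fix our conventions. A \emph{Lipschitz spacetime} $(M,g)$ is a smooth, connected, Hausdorff, second countable manifold of dimension $n\ge3$ with a time-oriented, locally Lipschitz metric of signature $(-,+,\dots,+)$. We fix a smooth complete Riemannian metric $h$ on $M$. Causal curves are locally Lipschitz, $L$ is the Lorentzian length and $\tau$ is the time separation. The facts from causality theory that we use are listed in Appendix~\ref{app} as (F1)--(F4).

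A causal curve is \emph{maximising} if each compact segment realises the time separation of its endpoints. A \emph{line} is an inextendible maximising causal curve. For $S\subseteq M$, a \emph{future $S$-ray} is a future inextendible causal curve that starts on $S$ and does not meet $I^+(S)$. Such a curve is achronal, hence null and maximising. Past $S$-rays are defined dually.

We write $R(V,X,X,V)=g(R(V,X)X,V)$, with $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. For Lipschitz $g$ the usual coordinate formulae define $R_{abcd}$ and $\Ric_{ab}$ as tensor distributions \cite{GT}, and curvature inequalities are meant distributionally. The Christoffel symbols $\Gamma$ are regarded as a vector-valued bilinear form. A \emph{surface} has codimension $2$.

\medskip
Section~\ref{sec:main} contains the definitions and main theorems. Section~\ref{sec:reg} treats the regularisation, and Section~\ref{sec:approx} constructs the approximating geodesics. We apply them to lines in Section~\ref{sec:max} and to trapped submanifolds in Section~\ref{sec:init}. Section~\ref{sec:proof} completes the proofs.

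\section{The main result}\label{sec:main}

The Christoffel symbols of a Lipschitz metric exist only almost everywhere, so we first have to say what a geodesic is. Filippov's notion of solution is customary. We use a more restrictive one, which makes the conclusion of incompleteness stronger.

Let $\Omega\subseteq M$ be the set of Lebesgue points of the first derivatives of $g$. It is independent of the chart and has full measure, and $g$ is differentiable at each of its points. Call a $C^{1,1}$-curve \emph{admissible} if it lies in $\Omega$ for almost all parameter values. Along such a curve the covariant derivative is defined almost everywhere in the usual way.

\begin{definition}\label{def:geod}
A $C^1$-curve $\gamma$ is a \emph{geodesic} if on each compact parameter interval it is the $C^1$-limit of admissible curves $\sigma_j$ with $\nabla_{\dot\sigma_j}\dot\sigma_j\to0$ in $L^1$. Vector fields $E_1,\dots,E_k$ along $\gamma$ are \emph{parallel} if, for one such sequence, they are uniform limits of Lipschitz fields $E_i^j$ along $\sigma_j$ with $\nabla_{\dot\sigma_j}E^j_i\to0$ in $L^1$.
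\end{definition}

For $g\in C^1$ these are the classical notions. In general, geodesics are preserved by affine changes of parameter and by locally $C^1$ limits, and $g(\dot\gamma,\dot\gamma)$ is constant along them. In a chart,
\begin{equation}\label{apriori}
 |\ddot\gamma|\le C|\dot\gamma|^2,\qquad |\dot E_i|\le C|\dot\gamma||E_i|,
\end{equation}
where $C$ is a local bound for $\Gamma$. Every geodesic is a Filippov solution of the geodesic equation, because weak-$*$ limits of $\Gamma\circ\sigma_j$ take values in the essential closed convex hull of $\Gamma$.

The \emph{strong energy condition} is
\begin{equation}\label{sec}
 \Ric(X,X)\ge0\quad\text{for all smooth timelike local vector fields }X .
\end{equation}
We say that \emph{the energy condition holds at} a causal vector $v$ if for each $\delta>0$ there is a neighbourhood $\mathcal U$ of $v$ in $TM$ such that $\Ric(X,X)\ge-\delta$ for all smooth timelike local fields $X$ with values in $\mathcal U$. This property is invariant under rescaling $v$. The \emph{null energy condition} requires it at all null vectors. It follows from \eqref{sec}, and also from the distributional null energy condition of \cite{Graf}.

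\begin{definition}\label{def:gen}
Let $\gamma$ be a causal $C^1$-curve with $\dot\gamma\ne0$. The \emph{genericity condition} holds along $\gamma$ if there are a parameter $u_0$, a vector $v\perp\dot\gamma(u_0)$, an open neighbourhood $\mathcal U$ of $(v,\dot\gamma(u_0))$ in $TM\oplus TM$, and a bounded measurable function $\psi$ near $\gamma(u_0)$, with the following properties.
\begin{enumerate}
\item $R(V,X,X,V)\ge X\psi$ for all smooth local fields $(V,X)$ with values in $\mathcal U$.
\item There are $u_1<u_0<u_2$ arbitrarily close to $u_0$, and constants $c_1<c_2$ depending on them, such that $\psi\le c_1$ near $\gamma(u_1)$ and $\psi\ge c_2$ near $\gamma(u_2)$.
\end{enumerate}
\end{definition}

This does not depend on the parametrisation, since $\psi$ may be rescaled.

\begin{remark}\label{rem:gen}
Let $u$ be a smooth function with $u=0$ and $du(\dot\gamma)=1$ at $\gamma(u_0)$, and shrink $\mathcal U$ so that $\frac12\le Xu\le2$. If $R(V,X,X,V)\ge c>0$ for all $(V,X)$ with values in $\mathcal U$, then $\psi=cu/2$ will do. Hence Definition~\ref{def:gen} follows from the genericity condition of \cite{KOSS}. For metrics with locally bounded curvature it therefore follows from that of \cite{GGKS}, and, given \eqref{sec}, for $C^2$-metrics from the classical one \cite[Lemma~3.5]{GGKS}. It also covers a curve that crosses an impulsive wave. Indeed, if $R(V,X,X,V)\ge c\,\delta(u)-C$, take $\psi=\frac c2H(u)-2Cu$, with $H$ the Heaviside function.
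\end{remark}

We turn to the initial conditions. Let $\tilde S$ be a $k$-dimensional spacelike $C^2$-submanifold, $1\le k\le n-2$, and let $p\in\tilde S$. In a chart, take a $C^2$-parametrisation $\Theta$ of $\tilde S$ such that $\Theta(0)=p$ and the vectors $e_i=\partial_i\Theta(0)$ are orthonormal. The \emph{convergence} of $\nu\in T_pM$ is
\begin{equation}\label{conv}
 \kk_{\tilde S}(\nu)=\operatorname*{ess\,lim\,inf}_{x\to p}\ \frac1k\sum_{i=1}^k g_p\big(\nu^\perp,\ \partial_i^2\Theta(0)+\Gamma(x)(e_i,e_i)\big),
\end{equation}
where $\nu^\perp$ is the normal part of $\nu$. By the transformation law of $\Gamma$, this depends neither on the chart nor on $\Theta$. If $g$ is $C^1$ near $p$, it is the inner product of $\nu$ with the mean curvature vector.

\begin{definition}\label{def:focus}
A future null normal $\nu$ to $\tilde S$ at $p$ is \emph{focusing} if $\kk:=\kk_{\tilde S}(\nu)>0$ and, in case $k<n-2$, the following holds. Let $\gamma\colon[0,1/\kk]\to M$ be a geodesic with $\dot\gamma(0)=\nu$, and let $E_1,\dots,E_k$ be parallel fields along it that start at an orthonormal basis of $T_p\tilde S$. Then for all $\lambda\in[0,1/\kk]$ and $\delta>0$,
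\begin{equation}\label{GScond}
 \sum_{i=1}^kR(V_i,X,X,V_i)\ge-\delta
\end{equation}
for all smooth local fields $(V_1,\dots,V_k,X)$ with values in some neighbourhood of the point $(E_1,\dots,E_k,\dot\gamma)(\lambda)$.
\end{definition}

Condition \eqref{GScond} is the curvature condition of \cite{GS}, in the form stable under perturbations used in \cite{KOSS}. As in \cite{GGKS}, we define trapping by means of support submanifolds.

\begin{definition}\label{def:trapped}
A non-empty compact $C^0$-submanifold $S$ of codimension $m$, $2\le m<n$, is \emph{future trapped} if each $p\in S$ lies on a spacelike $C^2$-submanifold $\tilde S\subseteq J^+(S)$ of codimension $m$ all of whose future null normals at $p$ are focusing. A point $p$ is \emph{future trapped} if each future $\{p\}$-ray $\gamma$ passes through a point of a spacelike $C^2$-surface $\tilde S\subseteq J^+(p)$ at which $\kk_{\tilde S}(\dot\gamma)>0$.
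\end{definition}

Lines and rays have $C^1$-parametrisations with non-vanishing velocity by (F3), so Definitions~\ref{def:gen} and~\ref{def:trapped} apply to them.

\begin{Theorem}[Hawking--Penrose for Lipschitz metrics]\label{main}
Let $(M,g)$ be a Lipschitz spacetime that
\begin{enumerate}[label=(A.\arabic*),leftmargin=3.4em]
\item is chronological;
\item satisfies the strong energy condition \eqref{sec};
\item satisfies the genericity condition along every line;
\item contains at least one of the following:
\begin{enumerate}[label=(\roman*)]
\item a non-empty compact achronal set without edge;
\item a future trapped surface;
\item a future trapped point;
\item a future trapped submanifold of codimension $2<m<n$.
\end{enumerate}
\end{enumerate}
Then $(M,g)$ is causally geodesically incomplete. More precisely, there is a future or past directed maximising causal geodesic $\gamma\colon[0,b)\to M$ with $b<\infty$ that has no endpoint at $b$.
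\end{Theorem}

\begin{Theorem}[Penrose for Lipschitz metrics]\label{penrose}
Let $(M,g)$ be a Lipschitz spacetime that has a non-compact Cauchy hypersurface and satisfies the null energy condition. If one of (A.4)(ii)--(iv) holds, then there is a future inextendible achronal null geodesic $\gamma\colon[0,b)\to M$ with $b<\infty$.
\end{Theorem}

\begin{remark}
Timelike geodesics are parametrised proportionally to proper time. A null curve of a Lipschitz metric, however, can have inequivalent geodesic parametrisations. For $g=-2\,du\,dv+2|u|\,dv^2+dx^2$, both $e^v$ and $-e^{-v}$ are geodesic parameters on the generators of $\{u=0\}$, as one sees by approximating from either side; compare \cite{BGG}. In the null case our theorems assert that at least one such parametrisation is incomplete. We do not know whether all of them must be. For $C^1$-metrics this ambiguity does not arise.
\end{remark}

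\section{Regularisation results}\label{sec:reg}

Throughout this section and the next, $\gamma\colon[0,1]\to M$ is a future directed maximising causal $C^{1,1}$-curve with $\dot\gamma\ne0$, and $p=\gamma(0)$. It may have self-intersections, so we begin by unfolding a neighbourhood of it.

\begin{Lemma}\label{tube}
There are a compact cylinder $K=[a_0,a_1]\times\bar B\subset\R\times\R^{n-1}$, with coordinates $(t,x)$, and a smooth local diffeomorphism $\Psi$ from a neighbourhood of $K$ to $M$, with the following properties. The slices $\{t=\mathrm{const}\}$ are spacelike for $\Psi^*g$, the function $t$ increases to the future, and $\gamma$ lifts to the interior of $K$.
\end{Lemma}
\begin{proof}
Extend $\gamma$ slightly as a $C^1$-curve, and choose $C^1$-fields $w_1,\dots,w_{n-1}$ along it that span spacelike hyperplanes. On a thin cylinder around $[0,1]\times\{0\}$, the map $(t,x)\mapsto\exp^h_{\gamma(t)}(x^iw_i(t))$ is a $C^1$ local diffeomorphism with spacelike slices, and it sends the axis to $\gamma$. A smooth map $\Psi$ that is sufficiently $C^1$-close to it is again a local diffeomorphism with spacelike slices. By the inverse function theorem, $\gamma$ has a lift through $\Psi$ close to the axis.
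\end{proof}

We work in $K$ and denote the pulled-back metric and the lifted curve by $g$ and $\gamma$ again. The curvature conditions are local, so they persist. Causal curves in $K$ project to causal curves in $M$ of the same length, so $\gamma$ is still maximising. Constants $C$ may depend on $K$ and on the choices made below, but never on $\eps$.

Let $\rho\ge0$ be a mollifier supported in the open unit ball. Following \cite{CG,Graf}, we mollify componentwise and narrow the light cones:
\[
 g_\eps=g*\rho_\eps+\Lambda\eps\,dt^2 .
\]
Its Christoffel symbols and curvature tensors are denoted by $\Gamma_\eps$, $R_\eps$ and $\Ric_\eps$. Part (iii) of the next lemma is essentially \cite[Prop.~3.1]{CGHKS}; we include a proof.

\begin{Lemma}\label{reg}
If $\Lambda$ is large enough, the following hold on $K$ for small $\eps$.
\begin{enumerate}
\item Every $g_\eps$-causal vector $v$ at $x$ satisfies $|v|\le C|dt(v)|$, and $g_{x'}(v,v)<(g_\eps)_x(v,v)\le0$ whenever $|x'-x|\le\eps$.
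\item $g_\eps=g+O(\eps)$, $|\partial g_\eps|\le C$ and $\Gamma_\eps=\Gamma*\rho_\eps+O(\eps)$.
\item The function
\[
 f_\eps=1_\Omega|\Gamma_\eps-\Gamma|+|R_\eps-R*\rho_\eps|+|\Ric_\eps-\Ric*\rho_\eps|
\]
satisfies $f_\eps\le C$, and $f_\eps\to0$ in $L^1(K)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Since $g$ is Lipschitz, $|g_{x'}-(g*\rho_\eps)_x|\le C_0\eps$ for $|x'-x|\le\eps$. A $g_\eps$-causal vector thus satisfies $g_x(v,v)\le C_0\eps|v|^2$. The slices are uniformly spacelike, so $|v|\le C_1|dt(v)|$ for small $\eps$, with $C_1$ independent of $\Lambda$. Any $\Lambda>C_0C_1^2$ now gives (i). Part (ii) follows from $\partial g_\eps=(\partial g)*\rho_\eps$ and the Lipschitz continuity of $g^{-1}$.

For (iii) it suffices to show that $f_\eps$ is bounded and tends to zero at every $x\in\Omega$. This is clear for $\Gamma_\eps-\Gamma$ and for the terms quadratic in $\Gamma$. In $R_{abcd}$ the second derivatives of $g$ occur linearly with constant coefficients, so they cancel exactly. The remaining terms come from $\Ric$. With $a$, $a_\eps$, $w$ denoting components of $g^{-1}$, $g_\eps^{-1}$, $\partial g$, they have the form
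\[
 \partial\big(a_\eps(w*\rho_\eps)-(aw)*\rho_\eps\big)(x)
 =\partial a_\eps(x)\,(w*\rho_\eps)(x)+\int\big(a_\eps(x)-a(x')\big)w(x')\,\partial\rho_\eps(x-x')\,dx' .
\]
This is bounded, because $|a_\eps(x)-a(x')|\le C\eps$ in the integral. If $x\in\Omega$, then replacing $w$ by the constant $w(x)$ changes it by $o(1)$. The result is $w(x)\big(\partial a_\eps(x)-(\partial a*\rho_\eps)(x)\big)$, which tends to zero.
\end{proof}

Choose a smooth function $\phi\ge0$ on $\R^n$ whose zero set is exactly $\gamma([0,1])$. After squaring it, we may assume that
\[
 \omega:=|\phi|+|\partial\phi|+|\partial^2\phi|
\]
vanishes on $\gamma$. On $K\times\R$, with last coordinate $y$ and projection $\pi$ onto $K$, define the smooth Lorentzian metrics
\[
 \hat g_\eps=g_\eps+(dy+\phi\,dt)^2 ,
\]
time-oriented by $t$. The field $\partial_y$ is Killing. Causal vectors of $\hat g_\eps$ project to $g_\eps$-causal vectors, and they satisfy $|\hat v|\le C|dt(\hat v)|$. Quantities belonging to $\hat g_\eps$ carry a hat. We write $\pi^*\Gamma_\eps$ for the Christoffel symbols of the product metric $g_\eps+dy^2$.

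\begin{Lemma}\label{kk}
On $K\times\R$ we have
\[
 |\hat\Gamma_\eps-\pi^*\Gamma_\eps|+|\hat R_\eps-\pi^*R_\eps|+|\hRic_\eps-\pi^*\Ric_\eps|\le C\,\omega\circ\pi .
\]
\end{Lemma}
\begin{proof}
The metric $\hat g_\eps$ and its first derivatives differ from those of the product metric by $O(\omega)$. This bounds the first term.

Now fix $x_0\in K$. The linear change of coordinates $y'=y+\phi(x_0)t$ commutes with $\pi$ and replaces $\phi$ by $\phi-\phi(x_0)$. Over $x_0$, the metric $\hat g_\eps$ then \emph{equals} the product metric $g_\eps+dy'^2$, while its first and second derivatives differ from those of the product by $O(\omega(x_0))$. The curvature is linear in the second derivatives and quadratic in the first, with coefficients depending only on the value of the metric. The first derivatives are bounded. Hence the curvature tensors of the two metrics differ over $x_0$ by $O(\omega(x_0))$.
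\end{proof}

\section{Approximating geodesics}\label{sec:approx}

We keep the notation of Section~\ref{sec:reg}, and we fix a smooth future timelike vector field $Z$ on $K$. We consider two cases, and in each we define an initial submanifold $\hat S_\eps\subset K\times\R$.

\smallskip\noindent
\emph{Case (P).} Nothing further is assumed, and $\hat S_\eps=\{(p,0)\}$. In this case focal points are conjugate points.

\smallskip\noindent
\emph{Case (S).} The point $p$ lies on a spacelike $C^2$-submanifold $\tilde S$ of dimension $1\le k\le n-2$, and $\gamma(1)\notin I^+(\tilde S)$. Parametrise $\tilde S$ near $p$ by $\Theta$ as in \eqref{conv}. Choose smooth maps $\Theta_\eps\to\Theta$ in $C^2$ with $\Theta_\eps(0)=p$, and put
\[
 \hat S_\eps=\big\{\big(\Theta_\eps(z)+(|z|^4+y^4)Z(p),\ y\big):\ |z|^2+y^2\le\varrho^2\big\}.
\]
We fix $\varrho$ so small that the following hold for small $\eps$.
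\begin{itemize}
\item $\hat S_\eps$ is a spacelike disc over the interior of $K$, on which $t-t(\gamma(1))$ is negative and bounded away from zero.
\item $\Theta(z)+(|z|^4+y^4)Z(p)\in I^+(\tilde S)$ whenever $(z,y)\ne0$.
\item No $\hat g_\eps$-causal curve in $K\times\R$ meets $\hat S_\eps$ twice.
\end{itemize}
To see that the last property can be arranged, note that for small $\varrho$ the chords of $\hat S_\eps$ are close in direction to the spacelike subspace $T_p\tilde S\times\R$. On the other hand, a causal curve joining two points of $\hat S_\eps$ is short, so its chord is close in direction to the causal cone at $(p,0)$.

\smallskip
When a sequence $\eps_j$ has been chosen, we abbreviate the index $\eps_j$ to $j$.

\begin{Proposition}\label{approx}
Suppose that the energy condition holds at every tangent vector of $\gamma$. Then, in either case, there are $\eps_j\to0$ and null $\hat g_j$-geodesics $\hs_j\colon[0,1]\to K\times\R$ that start normally from $\hat S_j$, have no focal points in $(0,1)$, and satisfy the following.
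\begin{enumerate}
\item The curves $\hs_j$ converge in $C^1$, and $\hs_j(0)\to(p,0)$. The curves $\sigma_j=\pi\circ\hs_j$ are admissible and converge to a geodesic parametrisation of $\gamma$.
\item If $\hat E_j$ is a bounded sequence of parallel fields along $\hs_j$ and $E_j=\pi_*\hat E_j$, then
\[
 \nabla_{\dot\sigma_j}E_j\to0\quad\text{and}\quad
 \hat R_j(\hat E_j,\dhs_j,\dhs_j,\hat E_j)-(R*\rho_j)(E_j,\dot\sigma_j,\dot\sigma_j,E_j)\to0\quad\text{in }L^1 .
\]
\item The negative part of $\hRic_j(\dhs_j,\dhs_j)$ tends to zero in $L^1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
For a future directed $g_\eps$-causal curve $\sigma$ in $K$ and a number $y_0$ with $(\sigma(0),y_0)\in\hat S_\eps$, set
\[
 \mathcal A_\eps(\sigma,y_0)=y_0+L_{g_\eps}(\sigma)-\int_\sigma\phi\,dt .
\]
Let $W_\eps(q)$ be the supremum of $\mathcal A_\eps$ over all such pairs for which $\sigma$ ends at $q$. Parametrised by $t$, these curves are uniformly Lipschitz. By (F2), $W_\eps$ is therefore upper semicontinuous, and the supremum is attained whenever there is a competitor. We call a pair attaining it a \emph{maximiser for $q$}.

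The \emph{lift} of $(\sigma,y_0)$ is the $\hat g_\eps$-null curve $\hs=(\sigma,y)$ given by
\[
 y(0)=y_0,\qquad \dot y=|\dot\sigma|_{g_\eps}-\phi\,\dot t .
\]
It ends at height $\mathcal A_\eps(\sigma,y_0)$. Every future directed $\hat g_\eps$-causal curve satisfies $\dot y\le|\dot\sigma|_{g_\eps}-\phi\,\dot t$. Hence $W_\eps(q)$ is the greatest height over $q$ that can be reached causally from $\hat S_\eps$.

\smallskip\noindent
\emph{Step 1: Competitors.} For $s>0$ let $\gamma_s(u)=\gamma(u)+s(e^{\kappa u}-1)Z(\gamma(u))$. Since $g$ is Lipschitz,
\[
 g(\dot\gamma_s,\dot\gamma_s)\le g(\dot\gamma,\dot\gamma)+s\,e^{\kappa u}\big(2\kappa\,g(\dot\gamma,Z)+C\big)+O(s^2),
\]
with $C$ independent of $\kappa$. Fix $\kappa$ so large that the bracket is negative. Then $\gamma_s$ is timelike for small $s$, and $\gamma_s\to\gamma$ in $C^1$ as $s\to0$.

Choose a closed ball $B_s$ around $\gamma_s(1)$, of positive radius at most $s$, and a number $\eps(s)\in(0,s]$, such that the curves $u\mapsto\gamma_s(u)+u(q-\gamma_s(1))$ are $g_\eps$-timelike for all $q\in B_s$ and $\eps\le\eps(s)$. These curves start at $p$, and $\phi=0$ on $\gamma$. Hence
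\begin{equation}\label{lower}
 W_\eps(q)\ge L(\gamma)-o(1)\quad\text{as }s\to0,\text{ uniformly for }q\in B_s,\ \eps\le\eps(s).
\end{equation}

\smallskip\noindent
\emph{Step 2: The maximisers converge to $\gamma$.} Let $s_j\to0$ and $\eps_j\le\eps(s_j)$, and let $(\sigma_j,y_j)$ be maximisers for points of $B_{s_j}$. Parametrise $\sigma_j$ on $[0,1]$ proportionally to $t$. Along a subsequence, $y_j\to y_\infty$ and $\sigma_j$ converges uniformly to a $g$-causal curve $\sigma$ ending at $\gamma(1)$. By Lemma~\ref{reg}(i), $L_{g_j}(\sigma_j)\le L(\sigma_j)$. So \eqref{lower} and (F2) give
\begin{equation}\label{select}
 L(\gamma)\le y_\infty+L(\sigma)-\int_\sigma\phi\,dt .
\end{equation}
We claim that $(\sigma(0),y_\infty)=(p,0)$. This is trivial in case (P). In case (S), $\sigma(0)$ would otherwise lie in $I^+(\tilde S)$, and by push-up so would $\gamma(1)$. As $\gamma$ is maximising, it follows that $L(\sigma)\le L(\gamma)$. Now \eqref{select} forces $\phi\circ\sigma=0$. Thus $\sigma$ is a parametrisation of $\gamma$.

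\smallskip\noindent
\emph{Step 3: The lifts are geodesics.} From now on $s$ is small, $\eps\le\eps(s)$, and we consider maximisers for points of $B_s$. By Step~2 they stay in the interior of $K$, and in case (S) their lifts start in the interior of the disc $\hat S_\eps$. No timelike curve from $\hat S_\eps$ near such a lift $\hs$ can reach its endpoint, since a greater height could then be reached as well. By \cite[Thm.~10.51]{ON}, $\hs$ is therefore a null pregeodesic, normal to $\hat S_\eps$ and without focal points before its endpoint. We parametrise it affinely on $[0,1]$.

Since $|\hat\Gamma_\eps|\le C$, the function $\log\dot t$ has bounded derivative with respect to $t$. The total increase of $t$ along $\hs$ is bounded above and away from zero. Hence
\[
 C^{-1}\le|\dhs|\le C,\qquad|\ddot{\hs}|\le C .
\]
So any sequence as in Step~2 has a subsequence whose lifts converge in $C^1$, and whose projections converge to a parametrisation of $\gamma$ with non-vanishing velocity.

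By Lemma~\ref{reg}(i), the constant vector field $\dot\sigma_j(\lambda)$ is $g$-timelike on the $\eps_j$-ball around $\sigma_j(\lambda)$. The energy condition and the compactness of $[0,1]$ therefore give, along such a subsequence,
\begin{equation}\label{ricmoll}
 (\Ric*\rho_j)(\dot\sigma_j,\dot\sigma_j)\ge-o(1)\quad\text{uniformly on }[0,1].
\end{equation}
In particular, by Lemmas~\ref{reg}(iii) and~\ref{kk}, all our lifts satisfy
\begin{equation}\label{ricC}
 \hRic_\eps(\dhs,\dhs)\ge-C
\end{equation}
once $s$ is small enough.

\smallskip\noindent
\emph{Step 4: Averaging.} Fix such an $s$ and $\eps\le\eps(s)$. Let $\mathcal N$ be the $n$-dimensional manifold of future null normal vectors to $\hat S_\eps$, equipped with a smooth positive density $d\nu$. Put $\Phi_r(\nu)=\pi(\exp(r\nu))$, where $\exp$ belongs to $\hat g_\eps$. Let $\mathcal J_r\ge0$ be the Jacobian of $\Phi_r$ with respect to $d\nu$ and $\mathrm{vol}_{g_\eps}$.

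Let $\mathcal M\subset\mathcal N$ be the set of initial velocities of the lifts of maximisers for points of $B_s$. It is relatively compact, and it is a Borel set because $W_\eps$ is Borel. Moreover $\Phi_1(\mathcal M)=B_s$. By the area formula, the finite measure $\mu=\mathcal J_1\,d\nu$ on $\mathcal M$ satisfies
\begin{equation}\label{mass}
 \mu(\mathcal M)\ge\mathrm{vol}_{g_\eps}(B_s)\ge C^{-1}|B_s| .
\end{equation}

We first show that
\begin{equation}\label{jac}
 \mathcal J_r\ge C^{-1}r^n\mathcal J_1\quad\text{on }\mathcal M,\text{ for }0<r<1 .
\end{equation}
Let $\nu\in\mathcal M$ and $\hs(r)=\exp(r\nu)$. Complete the radial vector at $\nu$ to a basis of $T_\nu\mathcal N$. The additional $n-1$ vectors generate Jacobi fields $Y_1,\dots,Y_{n-1}$ orthogonal to $\dhs$. Let $\mathsf Y(r)$ be the matrix of their components in a parallel orthonormal frame of the screen $\dhs^\perp/\R\dhs$. Up to sign and a factor independent of $r$,
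\[
 \mathcal J_r=\mathrm{vol}_{\hat g_\eps}(\partial_y,r\dhs,Y_1,\dots,Y_{n-1})=r\,\hat g_\eps(\partial_y,\dhs)\,\det\mathsf Y(r).
\]
The factor $\hat g_\eps(\partial_y,\dhs)$ is constant, because $\partial_y$ is Killing. As there are no focal points, $\zeta=|\det\mathsf Y|^{1/(n-1)}$ is positive on $(0,1)$. The congruence is normal to $\hat S_\eps$ and hence irrotational. So the Raychaudhuri equation and \eqref{ricC} give $\ddot\zeta\le c^2\zeta$ for a uniform constant $c>0$. Since $\zeta(0)\ge0$, the maximum principle yields $\zeta(r)\ge\zeta(1)\sinh(cr)/\sinh c$. This proves \eqref{jac}.

Next, $\Phi_r$ is injective on $\mathcal M$ for $0<r<1$. Suppose that $\Phi_r(\nu)=\Phi_r(\nu')=x$. Initial segments of maximisers are maximisers, so both geodesics pass through $(x,W_\eps(x))$. Following the first up to this point and the second afterwards, we obtain the lift of a maximiser for a point of $B_s$. By Step~3 it has no corner, so the two geodesics have the same direction there. Neither meets $\hat S_\eps$ twice, so they have the same initial point, and $\nu'$ is a multiple of $\nu$. Both reach $x$ at parameter $r$, whence $\nu'=\nu$.

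The area formula and \eqref{jac} now give, for every Borel function $f\ge0$,
\begin{equation}\label{compress}
 \int_{\mathcal M}f\circ\Phi_r\,d\mu\le Cr^{-n}\int_Kf\,dx .
\end{equation}
Apply this to the indicator function of a Borel null set containing $K\setminus\Omega$. By Fubini's theorem, the curve $r\mapsto\Phi_r(\nu)$ is admissible for $\mu$-almost every $\nu$. Applying \eqref{compress} to $f_\eps\le C$, and using \eqref{mass}, we get
\[
 \frac1{\mu(\mathcal M)}\int_{\mathcal M}\int_0^1f_\eps(\Phi_r(\nu))\,dr\,d\mu(\nu)
 \le C\int_0^1\min\Big\{1,\frac{\|f_\eps\|_{L^1(K)}}{r^n|B_s|}\Big\}\,dr .
\]
For fixed $s$, the right-hand side tends to zero as $\eps\to0$.

\smallskip\noindent
\emph{Step 5: Conclusion.} Take $s_j\to0$. By Step~4 there are $\eps_j\le\eps(s_j)$ and admissible maximisers $\sigma_j$ for points of $B_{s_j}$ with $\int_0^1f_j\circ\sigma_j\le1/j$. Pass to a subsequence as in Step~3. Then $\omega\circ\sigma_j\to0$ uniformly, so $(f_j+\omega)\circ\sigma_j\to0$ in $L^1$. By the definition of $f_j$ and Lemma~\ref{kk}, both expressions in (ii) are bounded almost everywhere by $C(f_j+\omega)\circ\sigma_j$. This proves (ii). The choice $\hat E_j=\dhs_j$ shows that the limit of the $\sigma_j$ is a geodesic, which completes (i). Finally, (iii) follows in the same way from \eqref{ricmoll}.
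\end{proof}

We will use the absence of focal points through the index form
\[
 \mathcal I_j(Y,Y')=\int\Big(\hat g_j(\dot Y,\dot Y')-\hat R_j(Y,\dhs_j,\dhs_j,Y')\Big)\,d\lambda-\hat g_j\big(\dhs_j,\mathrm{II}(Y,Y')\big)\Big|_{\text{initial point}} .
\]
Here $\mathrm{II}$ is the second fundamental form of $\hat S_j$, and the dot is the covariant derivative. By \cite[Prop.~10.41]{ON}, $\mathcal I_j$ is positive semidefinite on the piecewise smooth fields orthogonal to $\dhs_j$ that are initially tangent to $\hat S_j$ and vanish near the final point. Since $|\hat\Gamma_j|\le C$, parallel fields along $\hs_j$ that are bounded at one parameter value are uniformly Lipschitz, so they converge uniformly along a subsequence. By Proposition~\ref{approx}(ii), the projections of the limits are parallel in the sense of Definition~\ref{def:geod}.

\section{Maximising geodesics}\label{sec:max}

The parametrisation provided by Proposition~\ref{approx} may depend on the segment to which it is applied. The next lemma deals with this. Let $\gamma$ be a line or a ray, parametrised by $h$-arclength on $\R$ or $[0,\infty)$. We call a geodesic parametrisation of a piece of $\gamma$ \emph{normalised} if parameter $0$ corresponds to arclength $0$ and the velocity there is $\dot\gamma(0)$.

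\begin{Lemma}\label{param}
Suppose that for arbitrarily large $N$ the part of $\gamma$ over $[-N,N]$ has a normalised geodesic parametrisation whose domain is bounded above by a fixed number $T$. Then $\gamma$ has a normalised geodesic parametrisation whose domain is bounded above by $T$. The same holds for lower bounds.
\end{Lemma}
\begin{proof}
Let $w_N$ be the $h$-speed of the given parametrisation, as a function of arclength. Then $w_N(0)=1$, and by \eqref{apriori} the functions $\log w_N$ are locally uniformly Lipschitz. So a subsequence of $w_N$ converges locally uniformly to a function $w>0$. The parametrisation of $\gamma$ with speed $w$ is a locally $C^1$ limit of geodesics, and hence a geodesic. By Fatou's lemma, $\int_0^\infty w^{-1}\le T$.
\end{proof}

The following result needs no causality assumption.

\begin{Theorem}\label{nolines}
Let $(M,g)$ be a Lipschitz spacetime satisfying \eqref{sec}, and let $\gamma$ be a line along which the genericity condition holds. Then $\gamma$ has a geodesic parametrisation whose domain is not all of $\R$.
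\end{Theorem}

\begin{proof}
Parametrise $\gamma$ by $h$-arclength so that Definition~\ref{def:gen} holds with $u_0=0$ and data $v,\mathcal U,\psi$. By \eqref{apriori} there is $\ell_0\in(0,\frac12]$ with the following property. For every normalised geodesic parametrisation $\bar\gamma$ and every parallel field $E$ along it with $E(0)=v$,
\begin{equation}\label{inU}
 (E,\dot{\bar\gamma})\in\mathcal U\quad\text{and}\quad\tfrac12\le|\dot{\bar\gamma}|_h\le2\qquad\text{over the arclength interval }[-\ell_0,\ell_0].
\end{equation}
Choose compact intervals $\Delta_1\subset(-\ell_0,0)$ and $\Delta_2\subset(0,\ell_0)$ of the same length $\ell_1>0$, and constants $c_1<c_2$, such that $\psi\le c_1$ near $\gamma(\Delta_1)$ and $\psi\ge c_2$ near $\gamma(\Delta_2)$.

For $N\ge1$, apply Proposition~\ref{approx}, case (P), to $\gamma|_{[-N,N]}$. After one affine change of parameter, the curves $\sigma_j$ converge to a normalised geodesic parametrisation $\gamma_N\colon[-T_N^-,T_N^+]\to M$. By Lemma~\ref{param}, it suffices to bound $\min(T_N^-,T_N^+)$ independently of $N$. So let $1<T<\min(T_N^-,T_N^+)$.

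We use two piecewise linear functions of the parameter of $\gamma_N$. The first, $\eta$, equals $1$ on $[-1,1]$ and decreases linearly to $0$ at $\pm T$. The second, $\chi$, increases from $0$ to $1$ on the parameter interval corresponding to $\Delta_1$, decreases to $0$ on the one corresponding to $\Delta_2$, and is locally constant elsewhere. By \eqref{inU}, $\chi$ is supported in $[-1,1]$, and
\[
 \int\dot\eta^2=\frac2{T-1},\qquad\int\dot\chi^2\le\frac4{\ell_1}.
\]
Since $v\perp\dot\gamma(0)$ and $\phi=0$ on $\gamma$, we have $\hat g_j((v,0),\dhs_j(0))\to0$. Correcting $(v,0)$ by a small multiple of $(Z,0)$, we obtain parallel fields $\hat E_j\perp\dhs_j$ with $\hat E_j(0)\to(v,0)$. Along a subsequence, $E_j=\pi_*\hat E_j$ converges uniformly to a parallel field $E$ along $\gamma_N$ with $E(0)=v$. Put $\mathcal R_j=\hat R_j(\hat E_j,\dhs_j,\dhs_j,\hat E_j)$.

\smallskip\noindent
\emph{Upper bound.} Let $\xi$ be $\eta$ or $\chi$. The parallel fields orthogonal to $\dhs_j$, taken modulo $\dhs_j$, form a Euclidean space of dimension $n-1$. On it, $\hat E\mapsto\mathcal I_j(\xi\hat E,\xi\hat E)$ is a positive semidefinite quadratic form with trace
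\[
 \int\Big((n-1)\dot\xi^2-\xi^2\,\hRic_j(\dhs_j,\dhs_j)\Big).
\]
The largest eigenvalue is at most the trace. So Proposition~\ref{approx}(iii) gives
\[
 \limsup_j\ \mathcal I_j(\xi\hat E_j,\xi\hat E_j)\le(n-1)\,g(v,v)\int\dot\xi^2 .
\]
As $\eta=1$ on the support of $\chi$, we have $\mathcal I_j(\eta\hat E_j,\chi\hat E_j)=-\int\chi\mathcal R_j$. The Cauchy--Schwarz inequality for $\mathcal I_j$ now yields
\begin{equation}\label{upper}
 \limsup_j\Big|\int\chi\mathcal R_j\Big|\le(n-1)\,g(v,v)\sqrt{\frac8{\ell_1(T-1)}} .
\end{equation}

\smallskip\noindent
\emph{Lower bound.} By \eqref{inU}, for large $j$ and all $\lambda\in\operatorname{supp}\chi$, the constant fields $V=E_j(\lambda)$ and $X=\dot\sigma_j(\lambda)$ on the $\eps_j$-ball around $\sigma_j(\lambda)$ take values in $\mathcal U$. Testing Definition~\ref{def:gen}(i) against the mollifier gives
\[
 (R*\rho_j)(E_j,\dot\sigma_j,\dot\sigma_j,E_j)\ge\frac d{d\lambda}\big((\psi*\rho_j)\circ\sigma_j\big).
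\]
We multiply by $\chi$, integrate by parts and use Proposition~\ref{approx}(ii). This gives
\[
 \liminf_j\int\chi\mathcal R_j\ge\liminf_j\Big(-\int\dot\chi\,(\psi*\rho_j)\circ\sigma_j\Big)\ge c_2-c_1>0 .
\]
Comparison with \eqref{upper} bounds $T$ in terms of $n$, $g(v,v)$, $\ell_1$ and $c_2-c_1$, none of which depends on $N$.
\end{proof}

\section{Initial conditions}\label{sec:init}

Conditions (A.4)(ii)--(iv) are all handled by one focusing statement.

\begin{Proposition}\label{focus}
Let $(M,g)$ be a Lipschitz spacetime satisfying the null energy condition. Let $\tilde S$ be a spacelike $C^2$-submanifold of dimension $1\le k\le n-2$, and let $\gamma$ be a future $\tilde S$-ray. Then $\nu=\dot\gamma(0)$ is normal to $\tilde S$. If $\nu$ is focusing, then $\gamma$ has a geodesic parametrisation on a bounded interval $[0,b)$.
\end{Proposition}

\begin{proof}
Parametrise $\gamma$ by $h$-arclength, and apply Proposition~\ref{approx}, case (S), to $\gamma|_{[0,N]}$. After rescaling the parameter, the curves $\sigma_j$ converge to a normalised geodesic parametrisation $\gamma_N\colon[0,T_N]\to M$.

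Since $\hs_j(0)\to(p,0)$, the tangent spaces of $\hat S_j$ at $\hs_j(0)$ have orthonormal bases $\hat e^j_1,\dots,\hat e^j_{k+1}$ converging to $(e_1,0),\dots,(e_k,0),\partial_y$. These are orthogonal to $\dhs_j(0)$. Hence $\dhs_j(0)\to(\nu,0)$ and $\nu\perp T_p\tilde S$.

Now let $\nu$ be focusing, and write $\kk=\kk_{\tilde S}(\nu)$. By Lemma~\ref{param} it suffices to show that $T_N\le2/\kk$. Put
\[
 \beta^j_i=\hat g_j\big(\dhs_j(0),\mathrm{II}(\hat e^j_i,\hat e^j_i)\big).
\]
The quartic term in the definition of $\hat S_j$ has vanishing $2$-jet at the origin. By Lemmas~\ref{reg}(ii) and~\ref{kk}, it follows that $\beta^j_{k+1}\to0$ and
\[
 \beta^j_i=g_p\big(\nu,\ \partial_i^2\Theta(0)+(\Gamma*\rho_j)(\sigma_j(0))(e_i,e_i)\big)+o(1)\qquad(i\le k).
\]
Here $(\Gamma*\rho_j)(\sigma_j(0))$ is an average of $\Gamma$ over balls that shrink to $p$. So \eqref{conv} gives
\begin{equation}\label{beta}
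 \liminf_j\sum_{i=1}^k\beta^j_i\ge k\kk .
\end{equation}
Let $\hat E^j_i$ be the parallel translate of $\hat e_i^j$ along $\hs_j$. For $0<b<T_N$ put $\xi(\lambda)=\max(1-\lambda/b,0)$. Then
\begin{equation}\label{index}
 0\le\mathcal I_j(\xi\hat E^j_i,\xi\hat E^j_i)=\frac1b-\beta^j_i-\int_0^b\xi^2\,\hat R_j(\hat E^j_i,\dhs_j,\dhs_j,\hat E^j_i).
\end{equation}

Suppose first that $k=n-2$. Then the $n-1$ fields $\hat E^j_i$ form an orthonormal frame of the screen, so the curvature terms in \eqref{index} add up to $\hRic_j(\dhs_j,\dhs_j)$. Summing over $i\le k+1$, and using \eqref{beta} and Proposition~\ref{approx}(iii), we obtain $(n-1)/b\ge(n-2)\kk$. Hence $T_N\le2/\kk$.

Now suppose that $k<n-2$ and, for a contradiction, that $T_N>1/\kk$. Along a subsequence, the fields $E_i^j=\pi_*\hat E^j_i$, $i\le k$, converge uniformly to parallel fields $E_i$ along $\gamma_N$ with $E_i(0)=e_i$. Put
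\[
 Q_j=\sum_{i=1}^k(R*\rho_j)(E^j_i,\dot\sigma_j,\dot\sigma_j,E^j_i).
\]
Apply \eqref{GScond} to constant fields on $\eps_j$-balls, as in the proof of Theorem~\ref{nolines}. By compactness, $Q_j\ge-o(1)$ uniformly on $[0,1/\kk]$. The case $\lambda=1/\kk$, $\delta=1$ of \eqref{GScond} shows in addition that $Q_j\ge-1$ on some fixed interval $[1/\kk,1/\kk+\theta_0]\subset(0,T_N)$ for large $j$.

Take $b=1/\kk+\theta$ with $0<\theta\le\theta_0$, and sum \eqref{index} over $i\le k$. By \eqref{beta} and Proposition~\ref{approx}(ii),
\[
 0\le\frac kb-k\kk+\int_{1/\kk}^b\xi^2\le-\frac{k\kk\,\theta}b+\frac{\theta^3}{b^2}.
\]
This is false for small $\theta$. Hence $T_N\le1/\kk$.
\end{proof}

\begin{Proposition}\label{rays}
Let $(M,g)$ be a Lipschitz spacetime satisfying the null energy condition. Let $S$ be a future trapped submanifold, or let $S=\{p\}$ for a future trapped point $p$. Then every future $S$-ray has a final part with a geodesic parametrisation on a bounded interval $[0,b)$.
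\end{Proposition}
\begin{proof}
Let $\gamma$ be a future $S$-ray. Definition~\ref{def:trapped} provides a submanifold $\tilde S\subseteq J^+(S)$ through a point of $\gamma$; in the submanifold case this is the initial point. By push-up, $I^+(\tilde S)\subseteq I^+(S)$, so from that point on $\gamma$ is a future $\tilde S$-ray. By Proposition~\ref{focus} its tangent there is normal to $\tilde S$. It is then focusing by Definition~\ref{def:trapped}, and Proposition~\ref{focus} gives the claim.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

It remains to establish the causal part of the theorem. The argument is that of Hawking and Penrose \cite{HP}, rearranged so that it uses only push-up and limit curves. Causal versions of the singularity theorems for closed cone structures are given in \cite[Sec.~2.15]{Min19}. We use (F1) and (F2) freely, and all statements have time duals.

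\begin{Lemma}\label{imprison}
Let $(M,g)$ be a chronological Lipschitz spacetime without lines. Then every future inextendible causal curve eventually leaves each compact set for good.
\end{Lemma}
\begin{proof}
Otherwise there is such a curve $\sigma$, parametrised by $h$-arclength, and a sequence $t_j\to\infty$ such that $\sigma(t_j)$ converges. A subsequence of the curves $\sigma(t_j+\cdot)$ converges to an inextendible causal curve $\beta$. Since $\beta$ is not a line, it is not achronal, so $\beta(u)\ll\beta(w)$ for some $u,w$. As $\ll$ is open, $\sigma(t_i+u)\ll\sigma(t_j+w)$ for all large $i$ and $j$ in the subsequence. Choosing $t_i+u>t_j+w$ and using push-up, we contradict chronology.
\end{proof}

\begin{Lemma}\label{develop}
Let $(M,g)$ be a chronological Lipschitz spacetime without lines, and let $S$ be a non-empty compact set with no future $S$-ray. Put $A=I^+(S)$. Let $D$ be the set of points from which no past inextendible causal curve runs entirely in $\bar A$. Then:
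\begin{enumerate}
\item $J^-(D)\subseteq D$, and for each $x\in D$ the past directed causal curves from $x$ in $\bar A$ have bounded $h$-length;
\item $\partial A\cap D$ is relatively compact;
\item $A\cap D$ is not relatively compact.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) The first claim follows from $J^+(\bar A)\subseteq\bar A$, and the second from the limit curve theorem.

(ii) Let $x\in\partial A\cap D$. Take past directed timelike curves to $S$ from points of $A$ converging to $x$. A limit curve lies in $\bar A$, so it cannot be past inextendible. Hence it ends on $S$, and $x\in J^+(S)\setminus A$. A causal curve from $S$ to $x$ avoids $A$, by push-up. The causal curves from $S$ that avoid $A$ have bounded $h$-length, since otherwise a limit curve would be a future $S$-ray. This proves (ii).

(iii) Suppose the contrary. Choose a closed $h$-ball $B$ whose interior contains $S\cup\overline{A\cap D}$, and let $B'$ be the concentric closed ball with radius larger by $1$. By Lemma~\ref{imprison}, a future inextendible timelike curve from $S$ leaves $B$. So there is a point $x\in A\cap\partial B$.

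Points near $x$ lie in $A\setminus D$; choose one of them in $I^-(x)$. From it starts a past inextendible causal curve in $\bar A$, and this curve leaves $B'$ by Lemma~\ref{imprison}. Thus the open set $I^-(x)\setminus B'$ meets $\bar A$, and so it contains a point $z\in A$. A past directed timelike curve from $z$ to $S$ crosses $\partial B$ at a point $x'\in A$.

We have therefore joined an arbitrary point $x\in A\cap\partial B$ to another such point $x'$ by a past directed timelike curve of $h$-length at least $2$. Iterating gives a past inextendible timelike curve that returns to $B$ infinitely often. This contradicts Lemma~\ref{imprison}.
\end{proof}

\begin{Theorem}\label{causal}
Let $(M,g)$ be a chronological Lipschitz spacetime without lines. Then every non-empty compact set $S$ has a future $S$-ray.
\end{Theorem}
\begin{proof}
Suppose that $S$ has none, and let $A$ and $D$ be as in Lemma~\ref{develop}. Join $S$ by timelike curves to a sequence in $A\cap D$ that leaves every compact set. These curves lie in $D$, and they have a future inextendible limit curve $\sigma$. Since $\sigma$ is not an $S$-ray, it eventually lies in $A$.

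Put $P=I^-(\sigma)$. Each point of $P$ lies in the past of one of the approximating curves, so $P\subseteq D$. By Lemma~\ref{imprison}, applied to $\sigma$,
\begin{equation}\label{cofinal}
 \text{for each }x\in P\text{ the set }I^+(x)\cap A\cap P\text{ is not relatively compact.}
\end{equation}
Let $F=\overline{\partial A\cap P}$. It is compact by Lemma~\ref{develop}(ii). It is non-empty, because a past inextendible causal curve from a point of $A\cap P$ stays in $P$ and leaves $\bar A$.

We claim that there is no past $F$-ray. Suppose that $\beta$ is one, starting at $x\in F$. It lies in $\bar P$. If it met $P\subseteq D$, it would go on to reach a point $z\in P\setminus\bar A$. By \eqref{cofinal} there would be a timelike curve from $z$ to $A\cap P$. This curve crosses $\partial A$ inside $P$, so $z\in I^-(F)$, which is impossible. Hence $\beta\subseteq\bar P\setminus P$.

Now take points of $P$ converging to $x$, and use \eqref{cofinal} to join them to points of $P$ that leave every compact set. A limit curve is future inextendible, starts at $x$ and lies in $\bar P$. It avoids $P$, because $x\notin P$. Together with $\beta$ it forms an inextendible causal curve in the achronal set $\bar P\setminus P$. This is a line, and the contradiction proves the claim.

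Apply the time dual of Lemma~\ref{develop} to $F$. It gives points $p_j\in I^-(F)$ that leave every compact set, such that for each $j$ the future directed causal curves from $p_j$ in $\overline{I^-(F)}$ have bounded $h$-length. Since $F\subseteq\bar P\cap\partial A$, we have $p_j\in P\setminus A$. By \eqref{cofinal}, choose points $q_j\in I^+(p_j)\cap A\cap P$ that leave every compact set.

Every causal curve from $p_j$ to $q_j$ lies in $P$ and crosses $\partial A$, so it meets $F$. Before doing so it lies in $\overline{I^-(F)}$, and afterwards in $\bar A$. As $q_j\in D$, these curves have bounded $h$-length for each fixed $j$. By (F2), one of them, $\gamma_j$, is maximising.

Parametrise $\gamma_j$ by $h$-arclength with $\gamma_j(0)\in F$. A subsequence converges to an inextendible causal curve $\gamma$. For $u<w$, the semicontinuity of $L$ and of $\tau$ gives
\[
 L(\gamma|_{[u,w]})\ge\limsup_jL(\gamma_j|_{[u,w]})=\limsup_j\tau(\gamma_j(u),\gamma_j(w))\ge\tau(\gamma(u),\gamma(w)).
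\]
So $\gamma$ is a line, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $M$ contains a line, Theorem~\ref{nolines} provides the required geodesic. So suppose that there is no line. Let $S$ be the compact set given by (A.4). By Theorem~\ref{causal} there is a future $S$-ray $\gamma$. In cases (ii)--(iv), Proposition~\ref{rays} finishes the proof.

Case (i) cannot occur in the absence of lines. Since $S$ has no edge, each of its points has a neighbourhood in which every point lies on a timelike curve meeting $S$. This neighbourhood is contained in $I^-(S)\cup S\cup I^+(S)$. The ray $\gamma$ avoids $I^+(S)$ by definition, and it avoids $I^-(S)$ by achronality and push-up. So the set of parameters at which $\gamma$ lies in $S$ is open, closed and non-empty. Thus $\gamma$ stays in the compact set $S$, contradicting Lemma~\ref{imprison}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{penrose}]
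Let $S$ be the trapped submanifold, or the set consisting of the trapped point. By Proposition~\ref{rays} it suffices to find a future $S$-ray. Suppose that there is none. Then, as in the proof of Lemma~\ref{develop}(ii), the set $J^+(S)\setminus I^+(S)$ is relatively compact. By (F4) it equals $\partial I^+(S)$, which is therefore compact.

Let $\Pi$ be the projection onto the Cauchy hypersurface $\Sigma$ along a smooth timelike vector field. An integral curve that meets $I^+(S)$ leaves $J^+(S)$ towards the past, by (F4), and so it meets $\partial I^+(S)$. Conversely, an integral curve that meets $\partial I^+(S)$ enters $I^+(S)$. Hence $\Pi(I^+(S))=\Pi(\partial I^+(S))$ is non-empty, open in $\Sigma$ and compact. As $\Sigma=\Pi(M)$ is connected, $\Sigma$ is compact. This is a contradiction.
\end{proof}

\appendix
\section{Causality results for Lipschitz metrics}\label{app}

The following known facts hold in every Lipschitz spacetime.

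\begin{enumerate}[label=(F\arabic*),leftmargin=3em]
\item The relation $\ll$ is open, and it is unchanged if timelike curves are required to be piecewise smooth. The push-up principle holds: $x\le y\ll z$ or $x\ll y\le z$ implies $x\ll z$. The function $\tau$ is lower semicontinuous, and $\tau(x,y)>0$ if and only if $x\ll y$. See \cite{CG,GKSS,KS}.

\item A causal curve is future inextendible if and only if its future $h$-length is infinite. Let $\gamma_j$ be causal curves, parametrised by $h$-arclength, such that $\gamma_j(0)$ converges. Then a subsequence converges locally uniformly to a causal curve, possibly constant. The limit is inextendible in each direction in which the $h$-lengths diverge. In a direction in which they stay bounded, it ends at the limit of the endpoints. The length $L$ is upper semicontinuous under uniform convergence of uniformly Lipschitz causal curves on a compact interval. See \cite[Thms.~1.5 and~6.3]{Sa}.

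\item Every maximising causal curve has a locally $C^{1,1}$ parametrisation with non-vanishing velocity, and it is either everywhere timelike or everywhere null. See \cite[Thm.~1.1]{LLS} and the discussion there.

\item Suppose that $M$ has a Cauchy hypersurface $\Sigma$, that is, a set met exactly once by every inextendible causal curve. Then no future or past inextendible causal curve stays in a compact set. For compact $S$ and $x\in M$, the set $J^+(S)$ is closed and $J^+(S)\cap J^-(x)$ is compact. The projection onto $\Sigma$ along a smooth timelike vector field is continuous and open. See \cite[Secs.~3 and~5]{Sa}.
\end{enumerate}

\end{document}
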